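\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}
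\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{center}
{\LARGE\bf Conjugacy rigidity for nonsingular Bernoulli actions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We solve the isomorphism problem for the nonsingular Bernoulli actions of a nonamenable group that have a finite base space, nondegenerate marginals bounded away from zero, and Poincar\'e exponent greater than $1$. Two such actions are conjugate if and only if their marginals agree up to a relabelling of the base, a right translation and a square summable perturbation. When the exponent is less than $1$, the actions are dissipative and all conjugate. The classification follows from a rigidity theorem for arbitrary base spaces: every conjugacy preserves a canonical harmonic product measure. In the same range, every conjugacy between the nonsingular Gaussian actions of irreducible affine isometric actions, with linear parts contained in a multiple of the regular representation, comes from an affine isometry.
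\end{abstract}

\section{Introduction}

A countably infinite group $G$ and a family $(\mu_h)_{h\in G}$ of equivalent probability measures on a standard Borel space $X_0$ give rise to the \emph{Bernoulli action}
\begin{align}\label{eq:action}
G\actson (X,\mu)=\prod_{h\in G}(X_0,\mu_h):\qquad (g\cdot x)_h=x_{g^{-1}h}.
\end{align}
Write $H^2(\eta,\eta')=1-\int\sqrt{d\eta\,d\eta'}$. By Kakutani's theorem \cite{Kak48}, the action preserves the measure class of $\mu$ precisely when
\begin{align*}
B(g)=-\sum_{h\in G}\log\big(1-H^2(\mu_h,\mu_{gh})\big)
\end{align*}
is finite for every $g\in G$. It is then called \emph{nonsingular}. A \emph{conjugacy} between nonsingular actions of $G$ is an equivariant isomorphism that preserves the measure class.

When all the $\mu_h$ are equal, conjugacies are abundant. Base spaces of equal entropy give conjugate actions, by Ornstein \cite{Orn70} for $G=\Z$ and by Seward \cite{Sew22} for every $G$, and the converse holds for sofic groups \cite{Bow10}. For general marginals, much has been learned about conservativeness, ergodicity and Krieger type, see for instance \cite{VW17,BKV19,BV20}. Berendschot \cite{Ber22} showed that the actions with marginals $(1-t)\eta+t\mu_h$ undergo a phase transition: they are weakly mixing below a critical value of $t$ and dissipative above it. On the dissipative side there is only one conjugacy class. This paper asks what the action remembers on the other side.

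The earlier results in this direction concern particular families. Vaes and Wahl \cite[Section 7]{VW17} computed Connes invariants for Bernoulli actions of free products $\Z*\Lambda$ in which $\Lambda$ preserves the measure, and Vaes and Verjans \cite{VV22} obtained a partial classification of the associated factors. Arano, Isono and Marrakchi \cite[Theorem A]{AIM19} proved that the Gaussian actions of a nonelementary discrete group of tree automorphisms are pairwise nonconjugate below the critical parameter, when that parameter is finite. For $G=\Z$, Kosloff and Soo \cite{KS20,KS21} showed that part of the flexibility of the measure preserving theory survives, by constructing i.i.d.\ factors.

We prove that for nonamenable groups the picture is the opposite of Ornstein's. Define the \emph{Poincar\'e exponent}
\begin{align*}
\delta(\mu)=\inf\Big\{s>0:\sum_{g\in G}e^{-sB(g)}<+\infty\Big\}\in[0,+\infty].
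\end{align*}
If $\delta(\mu)<1$, the action is dissipative. We work under the assumption $\delta(\mu)>1$. For the families considered below, it holds whenever the action is nonamenable in the sense of Zimmer (Lemma \ref{lem:delta}), and it holds at every $t$ below the critical value of \cite{Ber22}. We do not treat the borderline case $\delta(\mu)=1$.

Suppose that $X_0$ is finite, with $|X_0|\geq2$. We call $(\mu_h)$ \emph{nondegenerate} if for every nonzero $t\in\R^{X_0}$ with $\sum_it_i=0$, the function $h\mapsto\sum_it_i\log\mu_h(i)$ does not belong to $\R1+\ell^2(G)$. For $X_0=\{0,1\}$ and marginals bounded away from zero, this only says that $\mu$ is not equivalent with an invariant product measure.

\begin{letterthm}\label{thm:A}
Let $G$ be a countable nonamenable group and let $X_0,Y_0$ be finite sets. Let $G\actson(X,\mu)=\prod_h(X_0,\mu_h)$ and $G\actson(Y,\nu)=\prod_h(Y_0,\nu_h)$ be nonsingular Bernoulli actions whose marginals are nondegenerate and uniformly bounded away from zero. Assume that $\delta(\mu)>1$. Then the two actions are conjugate if and only if there exist a bijection $\sigma\colon X_0\to Y_0$ and an element $k\in G$ such that
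\begin{align*}
\sum_{h\in G}H^2(\sigma_*\mu_h,\nu_{hk})<+\infty.
\end{align*}
\end{letterthm}

In particular, the cardinality of the base is a conjugacy invariant. Nondegeneracy cannot be dropped, as one sees by multiplying an action with two measure preserving Bernoulli actions of equal entropy.

Theorem \ref{thm:A} follows from a statement about individual conjugacies. We call a family $(\mu_h)$ \emph{tame} if it is of one of the following two kinds.
\begin{itemize}
\item \emph{Doeblin:} $X_0$ is arbitrary and $\sup_h\|\log d\mu_h/d\mu_e\|_\infty<+\infty$.
\item \emph{Gaussian:} $X_0=\R^d$ with $1\leq d\leq\infty$, and each $\mu_h$ is a translate of the standard Gaussian measure by a square summable vector.
\end{itemize}
Let $\lambda$ be the left regular representation. We call a probability measure $m$ on $G$ \emph{admissible} if it is symmetric and finitely supported and if $\|\lambda(m)\|<1$. Every nonamenable group has such measures. Given a tame nonsingular family, replace each $\mu_h$ by the normalized geometric mean $\prod_g\mu_{gh}^{m(g)}$ and iterate. This converges to a family that is fixed by the operation and whose product $\mu^{(m)}$ is equivalent with $\mu$, see Section \ref{sec:harmonic}. We call $\mu^{(m)}$ the \emph{$m$-harmonic product measure}.

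\begin{letterthm}\label{thm:B}
Let $G$ be a countable nonamenable group and let $G\actson(X,\mu)$ and $G\actson(Y,\nu)$ be nonsingular Bernoulli actions with tame marginals. Assume that $\delta(\mu)>1$. Then every conjugacy $\Phi\colon X\to Y$ satisfies
\begin{align*}
\Phi_*\mu^{(m)}=\nu^{(m)}\quad\text{for every admissible }m.
\end{align*}
\end{letterthm}

A priori, a conjugacy only preserves the cohomology class of the Radon--Nikodym cocycle. Theorem \ref{thm:B} says that it preserves the cocycle of $\mu^{(m)}$ exactly.

For an affine isometric action $\alpha\colon G\actson\cH$, let $\wh\alpha$ be the nonsingular Gaussian action of \cite{AIM19}, and let $\delta(\alpha)$ be the infimum of the $s>0$ for which $\sum_g\exp(-s\|\alpha_g(0)\|^2)<+\infty$. By \cite[Theorem B]{AIM19}, $\wh\alpha$ is dissipative if $\delta(\alpha)<1/8$. One calls $\alpha$ \emph{irreducible} if it has no proper nonempty closed invariant affine subspace. We say that two actions are \emph{stably conjugate} if their products with the measure preserving Bernoulli action $G\actson[0,1]^G$ are conjugate.

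\begin{letterthm}\label{thm:C}
Let $\alpha,\alpha'$ be affine isometric actions of a countable nonamenable group on separable real Hilbert spaces, with linear parts contained in a multiple of the regular representation. Assume that $\delta(\alpha)>1/8$.
\begin{enumerate}
\item If $\alpha$ and $\alpha'$ are irreducible, every conjugacy between $\wh\alpha$ and $\wh{\alpha'}$ is induced by an equivariant surjective affine isometry, and the centralizer of $\wh\alpha$ is trivial.
\item In general, $\alpha$ and $\alpha'$ each have a smallest nonempty closed invariant affine subspace. The actions $\wh\alpha$ and $\wh{\alpha'}$ are stably conjugate if and only if these subspaces are equivariantly isometric.
\end{enumerate}
\end{letterthm}

The phase transition of \cite{Ber22} is therefore also a transition for the isomorphism problem.

\begin{lettercor}\label{cor:D}
Let $G$ be nonamenable and let \eqref{eq:action} be nonsingular, without an equivalent invariant probability measure. Let $\eta$ be a probability measure on $X_0$ with $\sup_h\|\log d\mu_h/d\eta\|_\infty<+\infty$. Let $t_1>0$ be the critical value given by \cite[Theorems A and B]{Ber22} for the actions
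\begin{align*}
G\actson\prod_{h\in G}(X_0,(1-t)\eta+t\mu_h),\qquad t\in[0,1].
\end{align*}
These actions are pairwise nonconjugate for $t<t_1$ and pairwise conjugate for $t>t_1$.
\end{lettercor}

In Section \ref{sec:applications} we also classify up to stable conjugacy the actions of \cite{Ber22} on the edges of the Cayley tree of a free group, for bounded densities, and we give Bernoulli actions on $\{0,1\}^{\F_d}$ with trivial centralizer.

To prove Theorem \ref{thm:B}, we average the normalized measures $\sqrt{\mu\cdot g\mu}$ along a random walk on $G$. For a suitable walk these averages stay absolutely continuous in the limit, and they define a multiplicative chaos on the path space. A conjugacy transforms this chaos in a simple way, and $\mu^{(m)}$ can be recovered from it. Several ingredients are adapted from elsewhere. Multiplicative chaos and the size-biasing behind our moment estimate go back to Kahane and Peyri\`ere \cite{KP76,Kah85}, and the description of a chaos through a random shift of the measure is due to Shamov \cite{Sha16}. The idea of recovering a field by averaging logarithms of chaos masses is that of Berestycki, Sheffield and Sun \cite{BSS14}. Our entropy estimate is modelled on Kaimanovich's strip criterion \cite{Kai00}. For harmonic cocycles and their relation to irreducibility, see \cite{Bek17}.

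\section{Preliminaries}

From now on $G$ is countable and nonamenable, and \eqref{eq:action} is a nonsingular Bernoulli action with tame marginals. The letter $C$ denotes a positive constant that may change from line to line. It depends only on the marginals, unless other parameters are displayed.

\subsection{Tame families}

In the Doeblin case, fix a probability measure $\eta$ on $X_0$ such that the functions $\log d\mu_h/d\eta$ are uniformly bounded. Let $V=L^2_\R(\eta)\ominus\R1$, let $V_r\subset V$ be the set of functions with essential oscillation at most $r$, and let $a_h\in V$ be the centered version of $\log d\mu_h/d\eta$. In the Gaussian case, let $\eta$ be the standard Gaussian measure, let $V\subset L^2_\R(\eta)$ be the closed span of the coordinate functions, put $V_r=V$, and let $a_h\in V$ be the mean of $\mu_h$. In both cases $V_r$ is closed, convex and symmetric. We write $|\cdot|$ for the norm of $V$, we fix $r$ such that $a_h\in V_r$ for all $h$, and we put
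\begin{align*}
A(v)=\log\int e^v\,d\eta,\qquad\p(v)=e^{v-A(v)}\eta,\qquad\text{so that }\mu_h=\p(a_h).
\end{align*}
The Hessian of $A$ at $u$ is the covariance form of $\p(u)$. For $u\in V_{3r}$ it lies between $C^{-1}|\cdot|^2$ and $C|\cdot|^2$. In particular,
\begin{align}\label{eq:mixed}
|A(u+v+w)-A(u+v)-A(u+w)+A(u)|\leq C|v||w|
\end{align}
whenever the four arguments lie in $V_{3r}$, as they always will below.

For $\xi\in\ell^2(G,V)$, let $|\xi|\in\ell^2(G)$ be the pointwise norm, and put
\begin{align*}
\wh\xi(x)=\sum_h\big(\xi_h(x_h)-\mu_h(\xi_h)\big),\qquad\text{so that}\quad C^{-1}\|\xi\|\leq\|\wh\xi\|_{L^2(\mu)}\leq C\|\xi\|.
\end{align*}
If $\xi$ takes values in $V_{2r}$, then $\prod_h\p(a_h+\xi_h)$ is equivalent with $\mu$. Its density $L^\xi=\prod_hL^\xi_h(x_h)$ is a constant multiple of $\exp(\wh\xi)$. Comparing total variation with Hellinger distance gives $\|L^\xi-1\|_1\leq C\|\xi\|$.

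Put $(\lambda_ga)_h=a_{g^{-1}h}$ and $c(g)=\lambda_ga-a$. Nonsingularity means that $c(g)\in\ell^2(G,V)$. We have $c(gk)=c(g)+\lambda_gc(k)$ and $dg\mu/d\mu=L^{c(g)}$. For $\beta\in[0,1]$, put
\begin{align*}
B_\beta(g)=-\log\int\Big(\frac{dg\mu}{d\mu}\Big)^\beta d\mu
=\sum_h\Big((1-\beta)A(a_h)+\beta A(a_{g^{-1}h})-A\big((1-\beta)a_h+\beta a_{g^{-1}h}\big)\Big).
\end{align*}
Then $B=B_{1/2}$ and $B_\beta(g^{-1})=B_{1-\beta}(g)$. The bounds on the Hessian give
\begin{align}
&C^{-1}\|c(g)\|^2\leq B(g)\leq C\|c(g)\|^2,\label{eq:Bc}\\
&|B_\beta(gk)-B_\beta(g)-B_\beta(k)|\leq C\langle|c(g)|,\lambda_g|c(k)|\rangle,\label{eq:additive}\\
&2B(g)-B_{1/2+t}(g)-B_{1/2-t}(g)\leq Ct^2B(g).\label{eq:flat}
\end{align}
For \eqref{eq:additive}, apply \eqref{eq:mixed} with $u=a_{g^{-1}h}$, $v=(1-\beta)(a_h-u)$ and $w=\beta(a_{(gk)^{-1}h}-u)$.

\subsection{Harmonic product measures}\label{sec:harmonic}

Let $m$ be admissible. Then
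\begin{align*}
\lambda(m)^na-a=\sum_gm^{*n}(g)c(g)=\sum_{i<n}\lambda(m)^i\sum_gm(g)c(g)
\end{align*}
converges to some $\zeta\in\ell^2(G,V)$. The function $a+\zeta$ takes values in $V_r$ and is fixed by $\lambda(m)$. We define $\mu^{(m)}=\prod_h\p(a_h+\zeta_h)=L^\zeta\mu$. Thus $\mu=\mu^{(m)}$ if and only if $\sum_gm(g)c(g)=0$.

As a function of $(u,v)=(a_h,a_{g^{-1}h})$, each summand of $B_\beta(g)$ has a derivative of norm at most $C|u-v|$. So the functions $B^{(m)}_\beta$ associated to $\mu^{(m)}$ satisfy
\begin{align}\label{eq:perturb}
|B^{(m)}_\beta(g)-B_\beta(g)|\leq C\|\zeta\|\big(B(g)^{1/2}+\|\zeta\|\big).
\end{align}
In particular $\delta(\mu^{(m)})=\delta(\mu)$.

\begin{lemma}\label{lem:trivial}
The following are equivalent: (i) $B$ is bounded; (ii) $c$ is a coboundary in $\ell^2(G,V)$; (iii) all marginals of $\mu^{(m)}$ are equal; (iv) $\mu$ is equivalent with an invariant probability measure.
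\end{lemma}

\begin{proof}
Bounded cocycles are coboundaries, so (i) implies (ii). If $a+\zeta$ is $G$-invariant and $\zeta\in\ell^2(G,V)$, then $\lambda(m)^na\to a+\zeta$, so (ii) implies (iii). Clearly (iii) implies (iv). If $\mu=f^2\mu'$ with $f>0$ and $\mu'$ an invariant probability measure, choose $t>0$ with $\mu'(f\geq t)\geq3/4$. Then $e^{-B(g)}=\int f(x)f(g^{-1}x)\,d\mu'\geq t^2/2$.
\end{proof}

\begin{lemma}\label{lem:delta}
If $\sum_ge^{-B(g)}<+\infty$, the action is dissipative. If $\delta(\mu)\leq1$, it is amenable.
\end{lemma}

\begin{proof}
Write $S_g=\log dg\mu/d\mu$. In the first case $\sum_ge^{S_g/2}$ is integrable, so $\sum_ge^{S_g}<+\infty$ a.e., which is the usual criterion for dissipativity. Assume that $\delta(\mu)\leq1$. For $s>0$, the kernels
\begin{align*}
K_x(g,h)=\exp\big(-s\|c(g)-c(h)\|^2-s(S_g(x)-S_h(x))^2\big)
\end{align*}
are positive definite and satisfy $K_{kx}(kg,kh)=K_x(g,h)$. Since $e^{-su^2}\leq C(s)e^{u/2}$, the function $\sum_hK_x(e,h)$ is integrable by \eqref{eq:Bc}. Let $U$ be the set where it is at most $N$. By the Schur test, $1_U(g^{-1}x)K_x(g,h)1_U(h^{-1}x)$ is the matrix of a bounded positive operator $P_x$ on $\ell^2(G)$. The vectors $\xi_x=P_x^{1/2}\delta_e$ satisfy $\langle\xi_x,\lambda_g\xi_{g^{-1}x}\rangle=1_U(x)1_U(g^{-1}x)K_x(e,g)$. This tends to $1$ in measure when first $N\to\infty$ and then $s\to0$. A cluster point of the maps $F\mapsto\sum_h\xi_x(h)^2F(h,x)$ is therefore an equivariant conditional expectation $L^\infty(G\times X)\to L^\infty(X)$.
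\end{proof}

\subsection{Random walks}

For admissible $m$, put $\rho=\|\lambda(m)\|$ and $(\Omega,\PP)=(\supp m,m)^{\mathbb N}$. We write $\omega=(s_1,s_2,\dots)$ for the points of $\Omega$, $T$ for the shift, and $Z_n=s_1\cdots s_n$. A \emph{cylinder of length $k$} is a subset of $\Omega$ obtained by prescribing $s_1,\dots,s_k$. Let $\Ent$ denote Shannon entropy and let $\h(m)=\lim_n\Ent(Z_n)/n$. By \cite{Der80,KV83},
\begin{align}\label{eq:Shannon}
-\tfrac1n\log m^{*n}(Z_n)\to\h(m)\quad\text{a.s.}
\end{align}
We define random nonnegative functions on $G$ by
\begin{align*}
\gamma_i=\lambda_{Z_{i-1}}|c(s_i)|,\qquad\Gamma_{k,n}=\sum_{k<i\leq n}\gamma_i,\qquad\Gamma=\Gamma_{0,\infty},
\end{align*}
so that $|c(Z_n)-c(Z_k)|\leq\Gamma_{k,n}$. We also put $\bar\gamma=\E\gamma_1$ and $I_k=\langle\Gamma_{0,k},\Gamma_{k,\infty}\rangle$.

\begin{lemma}\label{lem:walk}
\begin{enumerate}
\item We have $\|\E\gamma_i\|\leq\rho^{i-1}\|\bar\gamma\|$. Hence $\E\Gamma\in\ell^2(G)$, the function $\langle\Gamma(\omega),\Gamma(\omega')\rangle$ is integrable on $\Omega\times\Omega$, and a.s.\ $c(Z_n)$ converges pointwise to some $c_\infty\in V^G$.
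\item The pair $(\lambda_{Z_k}^{-1}\Gamma_{0,k},\lambda_{Z_k}^{-1}\Gamma_{k,\infty})$ has the law of $(\Gamma_{0,k}(\omega),\Gamma(\omega'))$ on $\Omega\times\Omega$. Hence $\sup_k\E I_k<+\infty$ and $I_k/k\to0$ a.s.
\item For finite nonempty $D\subset G$, we have $\E\|\Gamma1_D\|^2\leq C(\rho)\,\E\|c(s_1)\|^2\log^2(2|D|)$, where $C(\rho)$ is increasing in $\rho$.
\item $B_\beta(Z_n)/n$ converges a.s.\ to a constant $\ell_\beta$. Writing $\ell=\ell(\mu,m)=\ell_{1/2}$, we have
\begin{align*}
\ell\leq\E B(s_1)+C\|\bar\gamma\|^2/(1-\rho)\qquad\text{and}\qquad\ell_{1/2+t}\geq(1-Ct^2)\ell.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
1. This follows from $\E\gamma_i=\lambda(m)^{i-1}\bar\gamma$.

2. Since $\lambda_s^{-1}|c(s)|=|c(s^{-1})|$, the first component is the function $\Gamma_{0,k}$ of the path with increments $s_k^{-1},\dots,s_1^{-1}$. The second component is $\Gamma\circ T^k$. So all $I_k$ are stochastically dominated by one integrable variable, and the Borel--Cantelli lemma applies.

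3. Let $\xi\in\ell^2(G)$ be random and let $g$ be an independent element of $G$ with law $m'$. The function $w=\E|\xi|^2$ satisfies $\|w\|_2\leq\|w\|_1=\E\|\xi\|^2$. Therefore
\begin{align}\label{eq:spread}
\E\|(\lambda_g\xi)1_D\|^2=\langle\lambda(m')w,1_D\rangle\leq\min\{1,|D|^{1/2}\|\lambda(m')\|\}\,\E\|\xi\|^2.
\end{align}
Apply this to each $\gamma_i$, and use Minkowski's inequality and $\sum_{i\geq0}\min\{1,|D|^{1/4}\rho^{i/2}\}\leq C(\rho)\log(2|D|)$.

4. Put $\Sigma_n=\sum_{i<j\leq n}\langle\gamma_i,\gamma_j\rangle$. For $i<j$ we have $\E\langle\gamma_i,\gamma_j\rangle=\langle\bar\gamma,\lambda(m)^{j-i-1}\bar\gamma\rangle$, so $\E\Sigma_n\leq n\|\bar\gamma\|^2/(1-\rho)$. Also, $\Sigma_{k+n}=\Sigma_k+\Sigma_n\circ T^k+\langle\Gamma_{0,k},\Gamma_{k,k+n}\rangle$. By \eqref{eq:additive}, both $-\Sigma_n$ and $B_\beta(Z_n)-C\Sigma_n$ are subadditive. Kingman's theorem gives the convergence and the first inequality. Since $m$ is symmetric, $\ell_\beta=\ell_{1-\beta}$, and the second inequality follows from \eqref{eq:flat}.
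\end{proof}

\subsection{Reverse hypercontractivity}

For $\kappa\in(0,1)$, define a $\mu$-preserving Markov operator $\cN=\bigotimes_h\cN_h$ as follows. In the Doeblin case, $\cN_hF=\kappa F+(1-\kappa)\mu_h(F)$. In the Gaussian case, $\cN_h$ is the Ornstein--Uhlenbeck operator of $\mu_h$ with correlation $\kappa$. If $\tau>0$ and $\kappa\leq(1-\tau)/(1+\tau)$, then
\begin{align}\label{eq:reverse}
\int(\cN F)^{-\tau}d\mu\cdot\int F^\tau d\mu\leq1\quad\text{for every positive }F\in L^2(\mu).
\end{align}
This is the reverse hypercontractive inequality $\|\cN F\|_{-\tau}\geq\|F\|_\tau$. It is due to Borell \cite{Bor82} for finite dimensional Gaussian spaces, and to Mossel, Oleszkiewicz and Sen \cite[Corollary 1.11]{MOS13} for finite products of finite probability spaces. It extends to our setting by conditioning $F$ on an increasing sequence of such factors and using Fatou's lemma.

\section{Multiplicative chaos along a random walk}

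We first construct a random walk whose entropy exceeds $\ell$. We then prove moment bounds for the chaos along any such walk.

\begin{proposition}\label{prop:entropy}
If $\delta(\mu)>1$ and $c$ is not a coboundary, there exists an admissible $m$ with $\h(m)>\ell(\mu,m)$.
\end{proposition}

\begin{proof}
Consider the affine action $g\cdot\xi=\lambda_g\xi+c(g)$ on $V^G$. An infinite subgroup has at most one fixed point in $\ell^2(G,V)$, and $G$ has none. So some finitely generated nonamenable subgroup $G_0$ has none. Let $m_0$ be an admissible measure whose support generates $G_0$. Put $\rho_0=\|\lambda(m_0)\|$, and let $\chi$ be the law of $c_\infty$ for the $m_0$-walk.

The measure $\chi$ has no atoms. Otherwise, since $\chi$ is $m_0$-stationary, its atoms of maximal mass form a finite $G_0$-invariant set. The event that $c_\infty$ lies in this set is shift invariant, so it has probability one. Then $\chi$ is $G_0$-invariant and $\E c_\infty\in\ell^2(G,V)$ is fixed by $G_0$, a contradiction.

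Fix $\delta'\in(1,\delta(\mu))$ and $\vartheta>0$ with $(1-2\vartheta)\delta'>1$. Since $\chi\times\chi$ gives no mass to the diagonal, there are a finite $F\subset G$ and an $\eps>0$ such that $\|(\xi-\xi')1_F\|\leq4\eps$ has $(\chi\times\chi)$-probability at most $\vartheta^2$. Hence
\begin{align}\label{eq:anti0}
\chi\{\xi:\|(\xi-y)1_F\|\leq2\eps\}\leq\vartheta\quad\text{for all }y\in V^G.
\end{align}

There are arbitrarily large $R$ for which $\{g:B(g)\leq R\}$ has at least $e^{\delta'R}$ elements. For such $R$, let $m_1$ be the uniform measure on a symmetric subset whose cardinality lies between $e^{\delta'R}$ and $e^{\delta'R}+2$. Put $k=\lceil R^{1/4}\rceil$ and
\begin{align*}
m=m_0^{*k}*m_1*m_0^{*k},\qquad D=\supp m.
\end{align*}
Then $m$ is admissible and $\rho\leq\rho_0^{2k}$. We have $\Ent(s_1)\geq\delta'R$ and $\log|D|\leq\delta'R+o(R)$ as $R\to\infty$. Write $s_1=uvw$, where $u,v,w$ are independent with laws $m_0^{*k},m_1,m_0^{*k}$.

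We first estimate $\ell$. The norms of $c(u)$ and $c(w)$ are $O(k)$ and that of $c(v)$ is $O(R^{1/2})$. By \eqref{eq:additive}, $B(s_1)\leq R+o(R)$. From $|c(s_1)|\leq|c(u)|+\lambda_u|c(vw)|$ we get $\|\bar\gamma\|=O(k+\rho_0^kR^{1/2})$. So Lemma \ref{lem:walk} gives
\begin{align}\label{eq:drift}
\ell(\mu,m)\leq R+o(R).
\end{align}

We turn to the entropy. For $n\geq1$ we have $|c(Z_n)-c(u)|\leq\lambda_u|c(vw)|+\sum_{i\geq2}\gamma_i$. By \eqref{eq:spread}, $\E\|(c(Z_n)-c(u))1_F\|=O(R^{1/2}\rho_0^{k/2})$, uniformly in $n$. Also, $c(u)$ can be coupled with a variable of law $\chi$ so that their difference on $F$ tends to zero in probability as $R\to\infty$. For large $R$, \eqref{eq:anti0} therefore gives
\begin{align}\label{eq:anti}
\PP\big(\|(c(Z_n)-y)1_F\|\leq\eps\big)\leq2\vartheta\quad\text{for all }n\geq1,\ y\in V^G.
\end{align}
Put $D(g)=\{s\in D:\|c(g)1_{sF}\|>\eps\}$ and let $n\geq2$. Since $\lambda_{s_1}^{-1}c(Z_n)=c(s_2\cdots s_n)-c(s_1^{-1})$, conditioning on $s_1$ and using \eqref{eq:anti} shows that $\PP(s_1\notin D(Z_n))\leq2\vartheta$. By Lemma \ref{lem:walk}.3,
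\begin{align*}
\E|D(Z_n)|\leq\eps^{-2}|F|\,\E\|\Gamma1_{DF}\|^2=O(R^3).
\end{align*}
Distinguishing whether or not $s_1\in D(Z_n)$, we get, uniformly in $n$,
\begin{align*}
\Ent(s_1\mid Z_n)\leq\log2+\log(1+\E|D(Z_n)|)+2\vartheta\log|D|\leq2\vartheta\delta'R+o(R).
\end{align*}
The mutual information of $s_1$ and $Z_n$ equals both $\Ent(Z_n)-\Ent(Z_{n-1})$ and $\Ent(s_1)-\Ent(s_1\mid Z_n)$. Hence $\h(m)\geq(1-2\vartheta)\delta'R-o(R)$. By \eqref{eq:drift}, this exceeds $\ell(\mu,m)$ for large $R$.
\end{proof}

In the rest of this section, $m$ is any admissible measure with $\h(m)>\ell(\mu,m)$, and constants may depend on $m$. Put
\begin{align*}
\xi_{k,n}=\tfrac12\big(c(Z_n)-c(Z_k)\big),
\end{align*}
which takes values in $V_r$. For $q\in(1,2)$, put
\begin{align*}
D_q(\xi)=\log\int(L^\xi)^qd\mu=\sum_hd(a_h,\xi_h),\qquad d(u,v)=A(u+qv)-qA(u+v)+(q-1)A(u).
\end{align*}
We have $d\geq0$, and the bound on the Hessian of $A$ gives
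\begin{align}\label{eq:d}
|d(u+w,v)-d(u,v)|\leq C|v||w|,\qquad|d(u,v+w)-d(u,v)|\leq C|w|(|v|+|w|),
\end{align}
as long as all arguments of $d$ lie in $V_r$.

The next lemma splits the coordinates into two parts. On one part, $\xi_{0,n}$ has about the same cost as $j$ steps of the walk. On the other part, an independent path is unlikely to overlap with it.

\begin{lemma}\label{lem:split}
There exist $q\in(1,2)$, numbers $0<\alpha<\alpha'$, an a.s.\ finite random variable $K\geq1$ and random subsets $O_j\subset G$ such that for a.e.\ $\omega$ and all $j\geq1$, $n\geq0$,
\begin{align}
D_q\big(\xi_{0,n}(\omega)1_{G\setminus O_j(\omega)}\big)&\leq K(\omega)+(q-1)\alpha j,\label{eq:cost}\\
\PP\big\{\omega':\langle\Gamma(\omega)1_{O_j(\omega)},\Gamma(\omega')\rangle>2\big\}&\leq K(\omega)e^{-\alpha'j}.\label{eq:overlap}
\end{align}
\end{lemma}

\begin{proof}
Fix $\ell<\alpha<\alpha'<\alpha''<\alpha'''<\h(m)$. We have $D_q(\xi_{0,n})=qB(Z_n)-B_{q/2}(Z_n)$. By Lemma \ref{lem:walk}.4, we can fix $q$ so close to $1$ that
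\begin{align}\label{eq:rate}
\lim_nD_q(\xi_{0,n})/n=q\ell-\ell_{q/2}<(q-1)\alpha\quad\text{a.s.}
\end{align}
Fix an integer $b\geq2$ with $\rho^b<e^{-\alpha'}$. For a finite set $F\subset G$, to be chosen below, put $O_j=O_j^1\cup O_j^2$, where
\begin{align*}
O_j^1=\{h:\Gamma_{bj,\infty}(h)\geq\Gamma_{0,bj}(h)\},\qquad O_j^2=\bigcup_{j\leq i<bj}Z_iF.
\end{align*}

\emph{Proof of \eqref{eq:cost}.} Put $e_j=\|\Gamma_{j,\infty}1_{G\setminus O_j}\|$. Comparing $\xi_{0,n}$ with $\xi_{0,\min(n,j)}$ by means of \eqref{eq:d}, we get
\begin{align}\label{eq:compare}
D_q(\xi_{0,n}1_{G\setminus O_j})\leq\max_{i\leq j}D_q(\xi_{0,i})+Ce_j(\|\Gamma_{0,j}\|+e_j).
\end{align}
Put $\gamma_i^F=\lambda_{Z_{i-1}}(|c(s_i)|1_{G\setminus F})$. Outside $O_j$ we have $\gamma_i=\gamma_i^F$ for $j<i\leq bj$, and $\Gamma_{bj,\infty}^2\leq\Gamma_{0,bj}\Gamma_{bj,\infty}$. Hence
\begin{align*}
e_j\leq\Big\|\sum_{i\leq bj}\gamma_i^F\Big\|+I_{bj}^{1/2},\qquad\text{while}\qquad\Big\|\sum_{i\leq n}\gamma_i^F\Big\|^2\leq2\sum_{i\leq n}\langle\gamma_1^F,\Gamma\rangle\circ T^{i-1}.
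\end{align*}
Put $\eps_F=\E\langle\gamma_1^F,\Gamma\rangle$. Then $\eps_\emptyset=\E\|\gamma_1\|^2+\E I_1$ is finite, and $\eps_F\to0$ as $F$ increases to $G$. By the ergodic theorem and Lemma \ref{lem:walk}.2, a.s.\ $\limsup_je_j^2/j\leq2b\eps_F$ and $\limsup_j\|\Gamma_{0,j}\|^2/j\leq2\eps_\emptyset$. If $F$ is large enough, \eqref{eq:rate} shows that a.s.\ the right hand side of \eqref{eq:compare} is at most $(q-1)\alpha j$ for all large $j$.

\emph{Proof of \eqref{eq:overlap}.} It suffices to bound the probability that the contribution of $O_j^1$, or of $O_j^2$, exceeds $1$. On $O_j^1$ we have $\Gamma\leq2\Gamma_{bj,\infty}$. By Markov's inequality, the first probability is at most $2\langle\Gamma_{bj,\infty}(\omega),\E\Gamma\rangle$. This is a.s.\ $O(e^{-\alpha'j})$, because $\sum_je^{\alpha'j}\langle\Gamma_{bj,\infty},\E\Gamma\rangle$ is integrable by our choice of $b$.

For $O_j^2$, put $\varsigma(h)=(\E\Gamma(h)^2)^{1/2}$. By Lemma \ref{lem:walk}.3, every finite nonempty subset $D$ of $U_i=\{h:\varsigma(h)^2>e^{-\alpha''i}\}$ satisfies $|D|e^{-\alpha''i}\leq C\log^2(2|D|)$. So $|U_i|\leq e^{\alpha''i+o(i)}$. For $f\in F$,
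\begin{align*}
\PP\big(Z_if\in U_i\text{ and }m^{*i}(Z_i)\leq e^{-\alpha'''i}\big)\leq|U_i|e^{-\alpha'''i},
\end{align*}
which is summable. By \eqref{eq:Shannon}, a.s.\ $\varsigma(Z_if)=O(e^{-\alpha''i/2})$. By Lemma \ref{lem:walk}.2, $\E\Gamma(Z_if)\leq2\E\Gamma(f)$, so a.s.\ $\Gamma(Z_if)=O(i^2)$. By the inequalities of Chebyshev and Minkowski, the second probability is at most
\begin{align*}
\Big(\sum_{j\leq i<bj}\sum_{f\in F}\Gamma(Z_if)\varsigma(Z_if)\Big)^2=O(j^6e^{-\alpha''j})=O(e^{-\alpha'j}).
\end{align*}
We let $K(\omega)\geq1$ be the smallest constant for which \eqref{eq:cost} and \eqref{eq:overlap} hold.
\end{proof}

Define the events
\begin{align*}
E_{k,N}=\{K\circ T^k\leq N\text{ and }I_k\leq N\}.
\end{align*}
By Lemma \ref{lem:walk}.2, $\inf_k\PP(E_{k,N})\to1$ as $N\to\infty$.

\begin{proposition}\label{prop:moments}
There exists $\tau>0$ with the following property. Let $N,\Lambda\geq1$ and $0\leq k\leq n$. Let $\Delta$ be a cylinder of length $k$ and let $\pi$ be a probability measure on $\Omega$ with $\pi\leq\Lambda1_{E_{k,N}}\PP(\,\cdot\mid\Delta)$. Then $W=\int L^{\xi_{k,n}}d\pi$ satisfies
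\begin{align*}
\int_X(W^{1+\tau}+W^{-\tau})\,d\mu\leq C(N,\Lambda).
\end{align*}
\end{proposition}

\begin{proof}
Fix $\eps>0$ with $(1+\eps)\alpha<\alpha'$. We first write $W$ as the image under $\cN$ of a similar mixture. For $\xi\in\ell^2(G,V)$ with values in $V_r$, put $\wt L_h^\xi=1+\kappa^{-1}(L_h^\xi-1)$ in the Doeblin case and $\wt L_h^\xi=L_h^{\xi/\kappa}$ in the Gaussian case. Then $\cN_h\wt L_h^\xi=L_h^\xi$.

\medskip
{\bf Claim.} If $\kappa$ is close enough to $1$, the $\wt L_h^\xi$ are positive probability densities, and
\begin{align}\label{eq:tilde}
\int\wt L_h^\xi\wt L_h^{\xi'}d\mu_h\leq e^{C|\xi_h||\xi'_h|},\qquad\int(\wt L_h^\xi)^qd\mu_h\leq\Big(\int(L_h^\xi)^qd\mu_h\Big)^{1+\eps}.
\end{align}

{\it Proof of claim.} By \eqref{eq:mixed}, the first inequality holds for $L$ in place of $\wt L$. In the Gaussian case, passing from $L$ to $\wt L$ multiplies the logarithms of both integrals by $\kappa^{-2}$. In the Doeblin case $e^{-r}\leq L_h^\xi\leq e^r$, which gives positivity. The first integral equals $1+\kappa^{-2}(\int L_h^\xi L_h^{\xi'}d\mu_h-1)$, and we use Bernoulli's inequality. For the second, put $\phi(t)=(1+t)^q-1-qt$. As $\phi(t)/t^2$ is continuous and positive on $(-1,+\infty)$, we have $\phi(t/\kappa)\leq(1+\eps)\phi(t)$ on $[e^{-r}-1,e^r-1]$ when $\kappa$ is close to $1$. So the second integral is at most $1+(1+\eps)(\int(L_h^\xi)^qd\mu_h-1)$, and Bernoulli's inequality proves the claim.

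\medskip
Fix such a $\kappa$. By \eqref{eq:tilde}, $\wt L^\xi=\prod_h\wt L_h^\xi$ converges in $L^2(\mu)$. Put $\wt W=\int\wt L^{\xi_{k,n}}d\pi$. This is a finite convex combination, and $W=\cN\wt W$.

Fix $\omega\in E_{k,N}\cap\Delta$, and put $\xi=\xi_{k,n}(\omega)$ and $U_j=Z_kO_j(T^k\omega)$. We have $\xi=\lambda_{Z_k}\xi_{0,n-k}(T^k\omega)$. By \eqref{eq:d}, replacing $a_h$ by $a_{Z_k^{-1}h}=a_h+c(Z_k)_h$ changes $\sum_{h\notin U_j}d(a_h,\xi_h)$ by at most $CI_k$. So \eqref{eq:cost} gives
\begin{align}\label{eq:costk}
D_q(\xi1_{G\setminus U_j})\leq CN+(q-1)\alpha j.
\end{align}
For $\omega'\in\Delta$, let $J(\omega')$ be the least $j\geq1$ with $\langle\Gamma_{k,\infty}(\omega)1_{U_j},\Gamma_{k,\infty}(\omega')\rangle\leq2$. By \eqref{eq:overlap}, $J$ is $\pi$-a.s.\ finite and $\pi(J=j)\leq\Lambda Ne^{-\alpha'(j-1)}$.

Write $\wt W=\sum_j\wt W_j$, where $\wt W_j$ is the contribution of $\{J=j\}$. Write $\wt L^\xi=P_jP'_j$, where $P_j$ is the product over $G\setminus U_j$ and $P'_j$ is the product over $U_j$. These two factors are independent and have integral $1$. By \eqref{eq:tilde} and \eqref{eq:costk},
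\begin{align*}
\int\wt W_jP'_j\,d\mu\leq C\pi(J=j),\qquad\int P_j^qP'_j\,d\mu\leq C(N)e^{(1+\eps)(q-1)\alpha j}.
\end{align*}
Put $\tau_0=1-1/q$. H\"older's inequality for the measure $P'_j\mu$ gives
\begin{align*}
\int\wt W^{\tau_0}\wt L^\xi d\mu\leq\sum_j\int\wt W_j^{\tau_0}P_jP'_j\,d\mu
&\leq\sum_j\Big(\int\wt W_jP'_j\,d\mu\Big)^{\tau_0}\Big(\int P_j^qP'_j\,d\mu\Big)^{1/q}\\
&\leq C(N,\Lambda)\sum_je^{-\tau_0(\alpha'-(1+\eps)\alpha)j}.
\end{align*}
Integrating over $\omega$ with respect to $\pi$, we get $\int\wt W^{1+\tau_0}d\mu\leq C(N,\Lambda)$.

Choose $\tau\in(0,\tau_0]$ with $\kappa\leq(1-\tau)/(1+\tau)$. Then $\|W\|_{1+\tau}\leq\|\wt W\|_{1+\tau}\leq C(N,\Lambda)$. By H\"older's inequality, $1=\int\wt W\leq(\int\wt W^\tau)^\tau(\int\wt W^{1+\tau})^{1-\tau}$. So $\int\wt W^\tau d\mu$ is bounded below, and \eqref{eq:reverse} bounds $\int W^{-\tau}d\mu$.
\end{proof}

We can now define the chaos. For $g\in G$ and $\omega\in\Omega$, consider the product measures
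\begin{align*}
\mu_{[g]}=L^{c(g)/2}\mu=e^{B(g)}\sqrt{\mu\cdot g\mu},\qquad\mu_{[\omega]}=\prod_h\p\big(a_h+\tfrac12c_\infty(\omega)_h\big).
\end{align*}
For $\phi\in L^\infty(\Omega)$, put $M_n(\phi)=\E[\phi L^{\xi_{0,n}}]\in L^1(\mu)$. By Proposition \ref{prop:moments} with $k=0$, the sequence $M_n(1_{E_{0,N}})$ is bounded in $L^{1+\tau}(\mu)$, while $\|M_n(1-1_{E_{0,N}})\|_1=1-\PP(E_{0,N})$. Hence
\begin{align}\label{eq:UI}
\text{the sequence }M_n(1)\text{ is uniformly integrable.}
\end{align}
If $F$ is bounded and depends on finitely many coordinates, then $\mu_{[Z_n]}(F)\to\mu_{[\omega]}(F)$ a.s. Together with \eqref{eq:UI}, this shows that $M_n(\phi)$ converges weakly in $L^1(\mu)$ to a function $M(\phi)$ such that
\begin{align*}
M(\phi)\mu=\int_\Omega\phi(\omega)\,\mu_{[\omega]}\,d\PP(\omega).
\end{align*}
We extend $M$ to all measurable $\phi\colon\Omega\to[0,+\infty]$ by monotone convergence.

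\section{Conjugacies preserve harmonic product measures: proof of Theorem \ref{thm:B}}

The proof rests on two propositions. The first describes how the chaos transforms under a conjugacy. The second says that when $\mu$ is harmonic, the logarithmic averages of the chaos are asymptotically constant.

Given a conjugacy $\Phi\colon(X,\mu)\to(Y,\nu)$, we use it to identify $Y$ with $X$, and we write $\nu=f^2\mu$ with $0<f<+\infty$. Objects associated to the product structure of $\nu$ carry a prime.

\begin{proposition}\label{prop:transform}
Assume that $\h(m)>\ell(\mu,m)$. Then $\h(m)>\ell(\nu,m)$, and there is a measurable function $\theta\colon\Omega\to(0,+\infty)$ such that
\begin{align*}
M(\theta\phi)=fM'(\phi)\quad\text{for all nonnegative }\phi\in L^\infty(\Omega).
\end{align*}
\end{proposition}

\begin{proof}
Define probability measures on $\Omega\times X$ by $Q_n=\PP(d\omega)\mu_{[Z_n]}(dx)$ and $Q'_n=\PP(d\omega)\nu_{[Z_n]}(dx)$. Then
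\begin{align}\label{eq:QQ}
Q'_n=f(x)\,w_n\,Q_n,\quad\text{where }w_n(\omega,x)=r_nf(Z_n^{-1}x)\text{ and }r_n=e^{B'(Z_n)-B(Z_n)}.
\end{align}
Since $g^{-1}\mu_{[g]}=\mu_{[g^{-1}]}$ and $m$ is symmetric, both $x$ and $Z_n^{-1}x$ have law $M_n(1)\mu$ under $Q_n$.

We have $r_n\int f(x)f(Z_n^{-1}x)\,d\mu_{[Z_n]}=1$. If $r_n>2t^2$, the integrand is therefore smaller than $t^{-2}$ on a set of $\mu_{[Z_n]}$-measure at least $1/2$. So
\begin{align}\label{eq:tight}
\sup_n\PP(r_n>2t^2)\leq4\sup_n\int_{\{f<1/t\}}M_n(1)\,d\mu\to0\quad\text{as }t\to\infty,
\end{align}
by \eqref{eq:UI}. It follows that $\ell(\nu,m)\leq\ell(\mu,m)<\h(m)$. Thus \eqref{eq:UI} also holds for $\nu$, and $M'$ is defined. Under $Q'_n$ the point $Z_n^{-1}x$ has law $M'_n(1)\nu$, so that
\begin{align}\label{eq:tightw}
\sup_nQ'_n(w_n>t)\to0\quad\text{as }t\to\infty.
\end{align}
For $t\in\mathbb N$, put $\theta_{n,t}(\omega)=\int\min\{w_n,t\}\,d\mu_{[Z_n]}$.

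\medskip
{\bf Claim.} For every bounded Borel function $F$ on $X$,
\begin{align*}
\E\Big|\int F\min\{w_n,t\}\,d\mu_{[Z_n]}-\theta_{n,t}\,\mu_{[\omega]}(F)\Big|\to0\quad\text{as }n\to\infty.
\end{align*}

{\it Proof of claim.} Replace $F$, and the function $f$ in the formula $w_n=r_nf(Z_n^{-1}x)$, by functions $F_0$ and $f_0\geq0$ of finitely many coordinates, with $\|F_0\|_\infty\leq\|F\|_\infty$. If these are close to $F$ and $f$ in $\mu$-measure, the expression changes by a small amount, uniformly in $n$. This follows from \eqref{eq:UI}, \eqref{eq:tight} and the absolute continuity of $\int\mu_{[\omega]}d\PP$. When $Z_n$ lies outside a fixed finite set, $F_0(x)$ and $f_0(Z_n^{-1}x)$ are independent under the product measure $\mu_{[Z_n]}$. This happens with probability tending to $1$, because $m^{*n}(g)\leq\rho^n$. Since $\mu_{[Z_n]}(F_0)\to\mu_{[\omega]}(F_0)$ a.s., the claim follows.

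\medskip
Pass to a subsequence along which $\theta_{n,t}\to\theta_t$ weakly$^*$ in $L^\infty(\Omega)$ for every $t\in\mathbb N$. The $\theta_t$ increase to a function $\theta\colon\Omega\to[0,+\infty]$. Let $\phi\geq0$ be bounded, and let $F\geq0$ be such that $F$ and $F/f$ are bounded. By the claim and by \eqref{eq:QQ},
\begin{align*}
\int\phi F\min\{w_n,t\}\,dQ_n&\to\int FM(\theta_t\phi)\,d\mu,\\
\int\phi Fw_n\,dQ_n=\int\phi\,\frac Ff\,dQ'_n&\to\int\frac FfM'(\phi)\,d\nu=\int FfM'(\phi)\,d\mu.
\end{align*}
The two left hand sides differ by at most $\|\phi\|_\infty\|F/f\|_\infty Q'_n(w_n>t)$. Letting $t\to\infty$ and using \eqref{eq:tightw}, we get $M(\theta\phi)=fM'(\phi)$. The right hand side is finite a.e., and it is nonzero if $\phi\neq0$. Taking for $\phi$ the indicator functions of $\{\theta=0\}$ and $\{\theta=+\infty\}$ shows that both sets are negligible.
\end{proof}

Put $\varpi(\eps)=\sup\{\|\E[1_E\Gamma]\|:\PP(E)\leq\eps\}$. Since $\|\E[1_E\Gamma]\|^2$ is the integral of $\langle\Gamma(\omega),\Gamma(\omega')\rangle$ over $E\times E$, Lemma \ref{lem:walk}.1 gives $\varpi(\eps)\to0$ as $\eps\to0$.

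\begin{proposition}\label{prop:log}
Assume that $\mu=\mu^{(m)}$ and $\h(m)>\ell(\mu,m)$. Let $N\geq1$ and $\eps>0$. Let $E_k\subset E_{k,N}$ be events with $\PP(E_k)\geq1-\eps$, and let $\theta$ be a measurable function with $N^{-1}\leq\theta\leq N$ on every $E_k$. Let $\mathcal A_k$ be the set of cylinders $\Delta$ of length $k$ with $\PP(E_k\mid\Delta)\geq1/2$, and put
\begin{align*}
R_k=\sum_{\Delta\in\mathcal A_k}\PP(\Delta)\log M(\theta1_{E_k\cap\Delta}).
\end{align*}
Then $R_k\in L^2(\mu)$, the sequence $R_k-\mu(R_k)$ is bounded in $L^2(\mu)$, and all its weak cluster points have norm at most $C\varpi(2\eps)$. Here $C$ depends only on the marginals.
\end{proposition}

\begin{proof}
For $n\geq k$ we have $L^{\xi_{0,n}}=z_{k,n}L^{\xi_{0,k}}L^{\xi_{k,n}}$, where $z_{k,n}$ depends only on $\omega$. By \eqref{eq:mixed}, $|\log z_{k,n}|\leq CI_k$, which is at most $CN$ on $E_k$.

Fix $\Delta\in\mathcal A_k$, and note that $\xi_{0,k}$ is constant on $\Delta$. Let $t_n$ be the total mass of $\theta z_{k,n}1_{E_k\cap\Delta}\PP$ and let $\pi_n$ be its normalization. Then $\pi_n\leq C(N)1_{E_{k,N}}\PP(\,\cdot\mid\Delta)$ and
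\begin{align*}
M_n(\theta1_{E_k\cap\Delta})=t_nL^{\xi_{0,k}}W_n,\qquad W_n=\int L^{\xi_{k,n}}d\pi_n.
\end{align*}
By Proposition \ref{prop:moments}, along a subsequence $t_n\to t_\Delta\in(0,+\infty)$ and $W_n\to W_\Delta$ weakly in $L^{1+\tau}(\mu)$. The functional $W\mapsto\int W^{-\tau}d\mu$ on nonnegative functions is convex and norm lower semicontinuous, hence weakly lower semicontinuous. Therefore
\begin{align}\label{eq:factor}
M(\theta1_{E_k\cap\Delta})=t_\Delta L^{\xi_{0,k}}W_\Delta,\qquad\int W_\Delta\,d\mu=1,\qquad\int W_\Delta^{-\tau}d\mu\leq C(N).
\end{align}
In particular $\|\log W_\Delta\|_2\leq C(N)$. Let $\Omega_k$ be the union of the cylinders in $\mathcal A_k$, so that $\PP(\Omega_k)\geq1-2\eps$. Since $\log L^\xi-\wh\xi$ is constant, \eqref{eq:factor} gives
\begin{align*}
R_k-\mu(R_k)=\wh{\zeta_k}+\Psi_k-\mu(\Psi_k),\quad\text{where }\zeta_k=\E[1_{\Omega_k}\xi_{0,k}],\quad\Psi_k=\sum_{\Delta\in\mathcal A_k}\PP(\Delta)\log W_\Delta.
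\end{align*}
As $\mu$ is $m$-harmonic, $\E\xi_{0,k}=0$. So $\zeta_k=-\E[1_{\Omega\setminus\Omega_k}\xi_{0,k}]$ and $\|\wh{\zeta_k}\|_2\leq C\varpi(2\eps)$.

It remains to prove that the bounded sequence $\Psi_k-\mu(\Psi_k)$ tends weakly to zero. Let $F\subset G$ be finite and let $\mathcal E$ be the conditional expectation that integrates out the coordinates in $F$. We have $\|L^\xi-\mathcal EL^\xi\|_1=\|L^{\xi1_F}-1\|_1\leq C\|\xi1_F\|$. Integrating with respect to $\pi_n$ and passing to the weak limit, we get
\begin{align*}
\sum_{\Delta\in\mathcal A_k}\PP(\Delta)\|W_\Delta-\mathcal EW_\Delta\|_1\leq C(N)\,\E\|\Gamma_{k,\infty}1_F\|\to0\quad\text{as }k\to\infty.
\end{align*}
For every $t>0$, \eqref{eq:factor} and the inequality $\log^+(t/W)\leq\tau^{-1}(t/W)^\tau$ give
\begin{align*}
\|\log W_\Delta-\log\max\{\mathcal EW_\Delta,t\}\|_1\leq t^{-1}\|W_\Delta-\mathcal EW_\Delta\|_1+C(N)t^\tau.
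\end{align*}
So the $L^1$-distance from $\Psi_k$ to the functions of the coordinates outside $F$ tends to zero. The covariance of $\Psi_k$ with any bounded function of the coordinates in $F$ thus tends to zero. As $F$ varies, these functions are dense in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $c$ is a coboundary, Lemma \ref{lem:trivial} shows that $\Phi_*\mu^{(m)}$ and $\nu^{(m)}$ are equivalent ergodic invariant probability measures, so they are equal.

Assume that $c$ is not a coboundary, and choose $m$ as in Proposition \ref{prop:entropy}. Replace $\mu$ and $\nu$ by $\mu^{(m)}$ and $\nu^{(m)}$. By \eqref{eq:perturb}, this does not change $\ell(\mu,m)$. Write $\nu=f^2\mu$ as above and let $\theta$ be given by Proposition \ref{prop:transform}. Given $\eps\in(0,1/4)$, choose $N$ such that the events
\begin{align*}
E_k=E_{k,N}\cap E'_{k,N}\cap\{N^{-1}\leq\theta\leq N\}
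\end{align*}
all have probability at least $1-\eps$. Apply Proposition \ref{prop:log} to $\mu$ with the function $\theta$, and to $\nu$ with the constant function $1$. By Proposition \ref{prop:transform}, the resulting functions satisfy
\begin{align*}
R_k-R'_k=p_k\log f,\qquad\text{where }p_k=\sum_{\Delta\in\mathcal A_k}\PP(\Delta)\in[1/2,1].
\end{align*}
Put $\mu_*=\min\{1,f^2\}\mu$. Both $L^2(\mu)$ and $L^2(\nu)$ map contractively to the Hilbert space $L^2(\mu_*)/\R1$. In particular $\log f\in L^2(\mu_*)$. Passing to weak limits along a subsequence, we find that the class of $\log f$ in $L^2(\mu_*)/\R1$ has norm at most $C(\varpi(2\eps)+\varpi'(2\eps))$. As $\eps$ is arbitrary, $f$ is constant, and so $\mu=\nu$.

This proves the theorem for one admissible $m$. With the normalization $\mu=\mu^{(m)}$ and $\nu=\nu^{(m)}$, the map $\Phi$ preserves the Radon--Nikodym derivatives. Centering their logarithms, we get
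\begin{align}\label{eq:linear}
\wh{c(g)}=\wh{c'(g)}\circ\Phi\quad\text{for all }g\in G.
\end{align}
If $m_1$ is any other admissible measure, $d\mu^{(m_1)}/d\mu$ is proportional to $\exp(\wh\zeta)$, where $\zeta=\lim_n\sum_gm_1^{*n}(g)c(g)$, and likewise for $\nu$. By \eqref{eq:linear}, $\wh\zeta=\wh{\zeta'}\circ\Phi$. Hence $\Phi_*\mu^{(m_1)}=\nu^{(m_1)}$.
\end{proof}

\section{Classification results: proof of Theorems \ref{thm:A} \& \ref{thm:C} and Corollary \ref{cor:D}}\label{sec:applications}

In the setting of Theorem \ref{thm:B}, assume that $\mu$ and $\nu$ are $m$-harmonic. Let $\mathcal K$ and $\mathcal K'$ be the closed linear spans of $c(G)$ and $c'(G)$. By \eqref{eq:linear}, there is a bounded invertible linear map
\begin{align}\label{eq:U}
U\colon\mathcal K\to\mathcal K'\quad\text{with}\quad Uc(g)=c'(g)\quad\text{and}\quad\wh{U\xi}\circ\Phi=\wh\xi.
\end{align}
To prove Theorem \ref{thm:A}, we compare the zeros of the Laplace transforms of $\wh\xi$ and $\wh{U\xi}$.

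\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\sigma$ and $k$ exist, then $\Phi(x)_{hk}=\sigma(x_h)$ is a conjugacy, by Kakutani's theorem.

Conversely, let $\Phi$ be a conjugacy. The hypotheses and the conclusion are unaffected when we pass to $\mu^{(m)}$ and $\nu^{(m)}$, so we may assume that \eqref{eq:U} holds. Take $\eta$ uniform and identify $V$ with $\R^{X_0}/\R1$, so that $a_h$ is the class of $\log\mu_h$. The dual of $V_\C$ is $V_\C^*=\{t\in\C^{X_0}:\sum_it_i=0\}$. By nondegeneracy, the differences $a_g-a_h$ span $V$. So every evaluation map $\mathcal K\to V\colon\xi\mapsto\xi_h$ is surjective. The same holds for $\nu$.

Let $\cZ=\{v\in V_\C:\sum_ie^{v(i)}=0\}$. This is a smooth hypersurface, and its tangent space at $v$ is the kernel of $e^v\in V_\C^*$, a vector defined up to a scalar. For $\xi\in\mathcal K_\C$,
\begin{align*}
\int e^{\wh\xi}\,d\mu=\prod_h\int e^{\xi_h-\mu_h(\xi_h)}d\mu_h.
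\end{align*}
The factors are $1+O(|\xi_h|^2)$, so the product vanishes if and only if $a_h+\xi_h\in\cZ$ for some $h$. By \eqref{eq:U}, the nonempty closed set $\mathcal Y=\{\xi\in\mathcal K_\C:a_e+\xi_e\in\cZ\}$ is therefore covered by the countably many closed sets $\{\xi:a'_k+(U\xi)_k\in\cZ'\}$. By Baire's theorem, one of these contains a nonempty relatively open subset $\mathcal O$ of $\mathcal Y$. We may moreover choose $\mathcal O$ inside any prescribed nonempty open subset of $\mathcal Y$. For the corresponding $k\in G$, write
\begin{align*}
P\xi=\xi_e,\qquad P'\xi=(U\xi)_k,\qquad v=a_e+P\xi,\qquad v'=a'_k+P'\xi.
\end{align*}
For $\xi\in\mathcal O$, the nonzero functional $P'^*(e^{v'})$ vanishes on the tangent space of $\mathcal Y$ at $\xi$. So it is proportional to $P^*(e^v)$. As $\xi$ runs through $\mathcal O$, the nonzero multiples of $e^v$ fill an open subset of $V_\C^*$. Thus the range of $P^*$ is contained in that of $P'^*$, and $|X_0|\leq|Y_0|$. By symmetry $|X_0|=|Y_0|$, so the two ranges coincide. Hence $P'=\Theta P$ for a real linear isomorphism $\Theta\colon V\to V'$. Put $w=a'_k-\Theta a_e\in V'$. Then $v'=\Theta v+w$, and taking $\xi=c(h^{-1})$ gives
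\begin{align}\label{eq:affine}
a'_{hk}=\Theta a_h+w\quad\text{for all }h\in G.
\end{align}
It remains to prove that $w=0$ and that $\Theta$ is induced by a bijection $X_0\to Y_0$.

\medskip
{\bf Case $|X_0|=2$.} Identify $V$ and $V'$ with $\R$ through the difference of the two coordinates, so that $\cZ=\cZ'=\pi i(2\Z+1)$. Choose $\mathcal O$ inside $\{v=\pi i\}$. Then $\Theta\pi i+w\in\cZ'$, so $w=0$ and $\Theta$ is an odd integer. By \eqref{eq:affine}, $\sup_h|a'_h|=|\Theta|\sup_h|a_h|\geq\sup_h|a_h|>0$. By symmetry equality holds, and $\Theta=\pm1$.

\medskip
{\bf Case $|X_0|\geq3$.} Put $J=(\Theta^*)^{-1}$. On $\mathcal O$, the vector $e^{v'}$ is proportional to $Je^v$. Fix $j\neq j'$ in $Y_0$ and put $n=\Theta^*(\delta_j-\delta_{j'})$. For $t=e^v$ in an open subset of $V_\C^*$, we get
\begin{align}\label{eq:ratio}
\frac{(Jt)_j}{(Jt)_{j'}}=\exp\Big(w(j)-w(j')+\sum_in_iv(i)\Big),\quad\text{so that}\quad\frac{d(Jt)_j}{(Jt)_j}-\frac{d(Jt)_{j'}}{(Jt)_{j'}}=\sum_in_i\frac{dt_i}{t_i}.
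\end{align}
Since $|X_0|=|Y_0|\geq3$, the linear forms $t_i$ on $V_\C^*$ are pairwise nonproportional, and so are the forms $(Jt)_j$. The logarithmic differentials of pairwise nonproportional linear forms have different poles, so they are linearly independent. It follows that there is a bijection $\iota\colon Y_0\to X_0$ such that $(Jt)_j$ is proportional to $t_{\iota(j)}$, and that $\Theta^*(\delta_j-\delta_{j'})=\delta_{\iota(j)}-\delta_{\iota(j')}$. This means that $\Theta v=v\circ\iota$. Then $(Jt)_j=t_{\iota(j)}$, and the first identity in \eqref{eq:ratio} gives $w(j)=w(j')$. So $w=0$ in $V'$.

\medskip
In both cases \eqref{eq:affine} says that $\nu_{hk}=\sigma_*\mu_h$ for a bijection $\sigma$ and all $h\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix an admissible $m$. The map $\sum_gm(g)\alpha_g$ is a strict contraction, and its fixed point lies in every nonempty closed invariant affine subspace. Take this point as the origin and put $c(g)=\alpha_g(0)$. Then $\sum_gm(g)c(g)=0$, and the closed span $\mathcal K$ of $c(G)$ is the smallest nonempty closed invariant affine subspace. Do the same for $\alpha'$.

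Let $\lambda^\infty$ be the infinite multiple of $\lambda$, whose Gaussian action is $G\actson[0,1]^G$. Every subrepresentation $\pi$ of $\lambda^\infty$ satisfies $\pi\oplus\lambda^\infty\cong\lambda^\infty$. So we may view $\alpha\times\lambda^\infty$ as an action on $\ell^2(G,V)$, with $V=\ell^2(\mathbb N)$. The function $a_h=c(h^{-1})_e$ satisfies $c(g)=\lambda_ga-a$. Translation by $a$ identifies $\wh\alpha\times[0,1]^G$ with the Bernoulli action with Gaussian marginals $\p(a_h)$. Its product measure $\mu$ is $m$-harmonic, and $B(g)=\|c(g)\|^2/8$, so that $\delta(\mu)=8\delta(\alpha)>1$.

A stable conjugacy thus gives a map $U\colon\mathcal K\to\mathcal K'$ as in \eqref{eq:U}. It is isometric, because $\xi\mapsto\wh\xi$ is isometric in the Gaussian case. It is equivariant, because $\alpha_g(c(k))=c(gk)$. Conversely, $\alpha\times\lambda^\infty\cong\alpha|_{\mathcal K}\times\lambda^\infty$. This proves 2.

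If $\alpha$ and $\alpha'$ are irreducible, then $\mathcal K$ and $\mathcal K'$ are their whole Hilbert spaces. Given a conjugacy $\Phi$ between $\wh\alpha$ and $\wh{\alpha'}$, apply the above to $\Phi\times\mathrm{id}$. The identity $\wh{U\xi}\circ\Phi=\wh\xi$ says that $\Phi$ is induced by $U$. If $\alpha=\alpha'$, then $U$ fixes every $c(g)$, so that $\Phi$ is the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
For $t>t_1$ the actions are dissipative and nonatomic, hence conjugate with $G\actson G\times[0,1]$.

Write $\mu^t$ for the product measure at parameter $t$ and $B^t$ for its function $B$. The affinity $1-H^2$ is jointly concave, and $1-u+uy\geq y^u$ for $u\in[0,1]$ and $y>0$. Since $\mu^s_h=(1-s/t)\eta+(s/t)\mu^t_h$, it follows that
\begin{align}\label{eq:monotone}
B^s\leq(s/t)B^t\quad\text{for }s<t.
\end{align}
Let $s<t<t'<t_1$. The action at $t'$ is not dissipative, so $\sum_g\exp(-B^{t'}(g))=+\infty$ by Lemma \ref{lem:delta}. By \eqref{eq:monotone}, $\delta(\mu^t)\geq t'/t>1$. Suppose that the actions at $s$ and $t$ are conjugate. By Theorem \ref{thm:B}, their harmonic product measures have the same function $B$. By \eqref{eq:perturb}, $|B^s-B^t|=O(1+(B^t)^{1/2})$. With \eqref{eq:monotone}, this forces $B^t$ to be bounded. For densities bounded above and below, the Hellinger distance is comparable with the $L^2(\eta)$-distance. So $B^1$ is bounded as well, which contradicts Lemma \ref{lem:trivial}.
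\end{proof}

Let $\mu_0,\mu_1$ be equivalent probability measures on $X_0$, and consider the Cayley tree of $\F_d$, with $2\leq d<\infty$. As in \cite[Section 4]{Ber22}, assign $\mu_0$ to the oriented edges that point towards the root and $\mu_1$ to the others. It is shown there that the resulting action of $\F_d$ is weakly mixing if $1-H^2(\mu_0,\mu_1)>(2d-1)^{-1/2}$, and dissipative otherwise. Let $\chi(\mu_0,\mu_1)$ be the law of $\log\frac{d(\mu_1\times\mu_0)}{d(\mu_0\times\mu_1)}$ under $\mu_0\times\mu_1$.

\begin{proposition}
Assume that $\log d\mu_1/d\mu_0$ and $\log d\nu_1/d\nu_0$ are bounded and that $1-H^2(\mu_0,\mu_1)>(2d-1)^{-1/2}$. The actions of $\F_d$ associated to $(\mu_0,\mu_1)$ and $(\nu_0,\nu_1)$ are stably conjugate if and only if $\chi(\mu_0,\mu_1)=\chi(\nu_0,\nu_1)$.
\end{proposition}

\begin{proof}
The group acts freely on the oriented edges with $2d$ orbits. So these actions, and their products with $[0,1]^{\F_d}$, are Bernoulli actions with Doeblin marginals. We have $B_\beta(g)=-|g|\log\int e^{\beta z}d\chi(z)$, and the assumption on $H^2$ says that $\delta(\mu)>1$. If the actions are stably conjugate, Theorem \ref{thm:B} and \eqref{eq:perturb} give $B_\beta(g)-B'_\beta(g)=O(|g|^{1/2})$. The two laws then have the same Laplace transform on $[0,1]$, so they are equal.

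Conversely, assume that the laws are equal. On $X_0^2\times[0,1]$ and $Y_0^2\times[0,1]$, the conditional measures given the likelihood ratio are nonatomic. So there is an isomorphism that sends $\mu_0\times\mu_1\times\mathrm{Leb}$ to $\nu_0\times\nu_1\times\mathrm{Leb}$ and preserves the likelihood ratio. It also sends $\mu_1\times\mu_0\times\mathrm{Leb}$ to $\nu_1\times\nu_0\times\mathrm{Leb}$. Applying it to each pair of edges $(g,gs),(gs,g)$, with $s$ a free generator, gives a stable conjugacy.
\end{proof}

\begin{example}
Let $g_1,\dots,g_d$ be free generators of $\F_d$, with $d\geq2$, and let $t_1,\dots,t_d\in\R$ with $t_1\neq0$. Define measures on $\{0,1\}$ by letting $a_h=\log(\mu_h(1)/\mu_h(0))$ be $t_i$ if the reduced word $h$ ends with $g_i$, and $0$ if it ends with none of $g_1,\dots,g_d$. Then $c(g_i^{-1})=t_i\delta_e$ and $\|c(g)\|^2\leq4(|g|+1)\max_it_i^2$. So $\delta(\mu)>1$ when the $t_i$ are small. We show that the centralizer of the action is then trivial.

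Let $\zeta$ be as in Section \ref{sec:harmonic}. Let $P$ be the projection of $\ell^2(\F_d)$ onto the orthogonal complement of the range of the harmonic cocycle $c(g)+\lambda_g\zeta-\zeta$. Then $P$ commutes with $\lambda$, and $t_iP\delta_e=(1-\lambda_{g_i}^{-1})P\zeta$. So $P\zeta$ is annihilated by the nonzero element $t_2(1-g_1^{-1})-t_1(1-g_2^{-1})$ of the group ring. Nonzero elements of $\C[\F_d]$ act injectively on $\ell^2(\F_d)$, by \cite{Lin92}. Hence $P\zeta=0$, so $P\delta_e=0$ and $P=0$. By \eqref{eq:U}, every element of the centralizer fixes $\wh\xi$ for all $\xi\in\ell^2(\F_d)$, and is therefore the identity.
\end{example}

\end{document}
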